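\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpt}{\mathbf K}
\newcommand{\One}{\mathbf 1}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\ggG}{\mathfrak g}
\newcommand{\uuu}{\mathfrak u}
\newcommand{\vvv}{\mathfrak v}
\newcommand{\Sie}{\mathfrak S}
\newcommand{\Ufrak}{\mathfrak U}
\newcommand{\BBB}{\mathcal B}
\newcommand{\CCC}{\mathcal C}
\newcommand{\EEE}{\mathcal E}
\newcommand{\FFF}{\mathcal F}
\newcommand{\LLL}{\mathcal L}
\newcommand{\OOO}{\mathcal O}
\newcommand{\PPP}{\mathcal P}
\newcommand{\VVV}{\mathcal V}
\newcommand{\WWW}{\mathcal W}
\newcommand{\std}{\mathrm{std}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
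\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title[Global coefficients for reductive groups]{A formula and bounds for the global coefficients in Arthur's trace formula for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected reductive group over a number field, and let $S$ be a sufficiently large finite set of places. We show that every unipotent global coefficient $a^G(u,S)$ in the fine geometric expansion of the trace formula is the constant Laurent coefficient of an explicit zeta function, formed from volumes of centralisers and $p$-adic orbital integrals. We deduce that the total mass of the coefficients is bounded by a power of the logarithm of the product of the primes in $S$.
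\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over a number field $F$ with adele ring $\A$. Arthur's fine expansion \cite{Ar85,Ar86} puts the geometric side of the trace formula for $G$ into the form
\[
J_{\text{geom}}(f)=\sum_{M}\frac{|W^M|}{|W^G|}\sum_\gamma a^M(\gamma,S)\,J_M^G(\gamma,f).
\]
The $J_M^G(\gamma,f)$ are weighted orbital integrals at a large finite set of places $S$, and the global arithmetic is contained in the coefficients $a^M(\gamma,S)$. By descent, these reduce to the coefficients of unipotent elements, whose existence is proved by an invariance argument that does not give their values. Arthur asks for a better understanding of them in \cite[p.~112]{Ar05}.

For semisimple $\gamma$ the coefficients are volumes. Beyond this they are known for groups of $F$-rank one \cite{Ho87}, for $\GL_3$, $\SL_3$ and $\Sp_4$ \cite{Fl82,HW18}, and for two infinite families of classes in $\GL_n$ \cite{Ch17,Ch18}. The subregular class of $G_2$ is treated in \cite{FHW18}. Hoffmann \cite{Ho16} has proposed to express all geometric terms by zeta integrals of prehomogeneous vector spaces, and has done so for the principal unipotent class; in general his programme depends on unproved hypotheses. For $\GL_n$, Matz \cite{Ma15} bounded all coefficients in terms of $S$ and $F$. The lack of bounds for other groups is the reason why the levels in the work of Matz and M\"uller on analytic torsion \cite{MM23} may only contain finitely many primes; see also \cite{Be26}.

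In this paper we give a formula for the coefficients of all unipotent classes in all groups $G$, and use it to bound them in terms of $S$.

\subsection*{Setup}
Since $a^M(u,S)$ does not depend on the ambient group, we take $M=G$. Let $\VVV\subseteq G$ be a geometric unipotent conjugacy class with a rational point $u_0$. The coefficients belonging to $\VVV$ are indexed by the finite set $\Ufrak^G_S$ of $G(F_S)$-conjugacy classes in $\VVV(F)$. Let $r=r(\VVV)$ be the largest corank of a Levi $F$-subgroup $M$ such that $\VVV$ is induced from the class of an element of $M(F)$.

Call a parabolic subgroup $P$ \emph{inducing} for a unipotent element $x$ if $x\in P$ and the conjugacy class of $x$ meets $xU_P$ in a dense subset, where $U_P$ is the unipotent radical. There are only finitely many such $P$. For $\gamma\in\VVV(F)$ let $\PPP_\gamma$ be the set of maximal parabolic $F$-subgroups which are inducing for $\gamma$.

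A parabolic subgroup $P$ acts on the line $\ell_P=\det\uuu_P\subseteq\bigwedge\ggG$ by a character $\chi_P$. Choose a non-zero $w_P\in\ell_P(\bar F)$ for each $P$ over $\bar F$ which is inducing for $u_0$. For $\gamma=\eta u_0\eta^{-1}\in\VVV(F)$ with $\eta\in G(\bar F)$, and $P\in\PPP_\gamma$, put $w_{\gamma,P}=\eta\, w_{\eta^{-1}P\eta}$ and
\[
h_{\gamma,P}(g)=-\sum_{v\notin S}\log\|g_v^{-1}w_{\gamma,P}\|_v,\qquad g\in G(\A^S).
\]
Here $\|\cdot\|_v$ is the maximum norm for a fixed $F$-basis of $\bigwedge\ggG$. For a vector over $\bar F$ we take the geometric mean over its images under the $F$-embeddings $\bar F\to\bar F_v$.

Let $G_\gamma^+$ be the centraliser of $\gamma$ and $G_\gamma$ its identity component. Put $\aaa_\gamma=\Hom(X_F(G_\gamma),\R)$ and $\aaa_\gamma^G=\aaa_\gamma/\aaa_G$. Every $P\in\PPP_\gamma$ contains $G_\gamma$, so $\chi_P$ is a linear form on $\aaa_\gamma^G$. Let $e_P\geq1$ be the sum, with multiplicities, of the heights of the $F$-roots in $\uuu_P$, and set
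\[
h_\gamma(H,g)=\max\Big\{0,\ \frac{\chi_P(H)+h_{\gamma,P}(g)}{e_P}\ \ (P\in\PPP_\gamma)\Big\}.
\]
The zeta function of $u\in\Ufrak_S^G$ is
\begin{equation}\label{zeta}
\xi^S(u,s)=\sum_{\gamma}\frac{\vol(G_\gamma(F)\backslash G_\gamma(\A)^1)}{[G^+_\gamma(F):G_\gamma(F)]}
\int_{G_\gamma(\A^S)\backslash G(\A^S)}\One_{\cpt^S}(g^{-1}\gamma g)\int_{\aaa_\gamma^G}e^{-s\,h_\gamma(H,g)}\,dH\,dg,
\end{equation}
where $\gamma$ runs over the $G(F)$-conjugacy classes contained in $u$, and $\cpt^S$ is the maximal compact subgroup outside $S$. The measures are specified in \S\ref{sec_measures}.

\subsection*{Results}
Fix a finite set of places $S_0$ which is sufficiently large in terms of $G$ and the above choices. For $S\supseteq S_0$ let $N_S\geq2$ be the product of the residue field cardinalities $q_v$ over the finite places in $S$.

\begin{theorem}\label{thm_formula}
There is $\vartheta>0$ such that the following holds for all finite $S\supseteq S_0$ and all $u\in\Ufrak^G_S$. The expression \eqref{zeta} converges absolutely for $\Re s>0$. It continues holomorphically to $\Re s>-\vartheta$, apart from a pole of order at most $r(\VVV)$ at $s=0$, and
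\[
a^G(u,S)=\res_{s=0}\frac{\xi^S(u,s)}{s}.
\]
\end{theorem}

The principal part of $\xi^S(u,s)$ is given by the coefficients of the proper Levi subgroups; see \eqref{polynomial} and \eqref{laplace}.

\begin{theorem}\label{thm_bound}
Let $f_{S_0}\in C_c^\infty(G(F_{S_0}))$ be non-negative. There are constants $C,\kappa>0$ such that for all finite $S\supseteq S_0$
\begin{equation}\label{mass}
\sum_{u\in\Ufrak_S^G}|a^G(u,S)|\;J_G^G\big(u,f_{S_0}\otimes\One_{\cpt_{S\setminus S_0}}\big)\leq C(\log N_S)^{r(\VVV)}.
\end{equation}
If the orbital integrals are normalised by Rao's formula \eqref{rao}, then $|a^G(u,S)|\leq CN_S^\kappa$ for every $u$.
\end{theorem}

\begin{rem}
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{thm_formula} and \eqref{mass} hold for any normalisation of the invariant measures on the classes. Suppose that at each $v\in S\setminus S_0$ every class meets $\cpt_v$ in a set of measure one, as it does in \cite{Ma15} at the unramified places, and fix measures at $S_0$. Then \eqref{mass} says that $\sum_u|a^G(u,S)|\ll(\log N_S)^{r(\VVV)}$.
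\item For $\SL_2$ the bound \eqref{mass} is sharp up to a factor $\log\log N_S$, and with Rao's normalisation a single coefficient can exceed every power of $\log N_S$ (\S\ref{sec_examples}). So the bound of \cite{Ma15} does not extend to other groups in its original shape.
\item Our constants depend on $G$ and $F$. We do not study their dependence on the discriminant of $F$, which is the subject of the conjecture in \cite{Ma15}.
\end{enumerate}
\end{rem}

\begin{cor}\label{cor_general}
Let $M$ be a Levi subgroup of $G$, and let $\gamma\in M(F)$ have semisimple part $\sigma$, elliptic in $M$. If $S$ is sufficiently large in terms of $\sigma$, then
\[
a^M(\gamma,S)=[M_\sigma^+(F):M_\sigma(F)]^{-1}\sum_u\res_{s=0}\frac{\xi^S_{M_\sigma}(u,s)}{s},
\]
where $u$ runs over the $M_\sigma(F_S)$-classes of unipotent elements of $M_\sigma(F)$ for which $\sigma u$ is $(M,S)$-equivalent to $\gamma$.
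\end{cor}
The coefficients vanish if $\sigma$ is not elliptic, so this determines all coefficients of the fine expansion.

\subsection*{Further remarks}
\begin{itemize}
\item If $r(\VVV)=0$, then \eqref{zeta} does not depend on $s$. That no regularisation is needed in this case is known, cf.\ \cite{FHW18}. For the other classes the sum over $\gamma$, the integral over $g$ and the integral over $H$ can each diverge at $s=0$.
\item Zeta functions of prehomogeneous vector spaces occur among the series \eqref{zeta}. In \S\ref{sec_examples} we obtain Shintani's zeta functions of symmetric matrices from $\Sp_{2n}$. We make no claim about continuation beyond $\Re s>-\vartheta$. See \cite{FL24} for the convergence and the first pole of prehomogeneous zeta functions.
\item The closest earlier result is \cite{Ch17}, where weights built from Richardson parabolic subgroups give the coefficients of those classes of $\GL_n$ for which the global weighted orbital integral converges. The role of the inducing parabolic subgroups in general was recognised by Hoffmann \cite{Ho16}. Our counting of non-generic points follows the idea of \cite{Ch18}; see also \cite{FL16}. The induction over Levi subgroups with special test functions and the extrapolation of polynomials are used in \cite{Ma15}, and quantifier elimination is used for uniform $p$-adic estimates in \cite{CGH16}.
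\item The main new step is to deform the metrics on the flag varieties which enter into the truncation. The fine expansion remains valid with the same coefficients and deformed weights. We show that the metrics can be chosen so that the weights of all proper Levi subgroups vanish simultaneously at a prescribed point of $\VVV(F_S)$. This isolates $a^G(u,S)$.
\end{itemize}

\subsection*{Outline}
Heights and their deformations are introduced in \S\ref{sec_notation}. In \S\ref{sec_classes} we recall Arthur's results and construct the special metrics and test functions, and in \S\ref{sec_orbital} we evaluate orbital integrals on them. Section \ref{sec_reduction} contains the reduction theory. The two theorems are deduced in \S\ref{sec_main} from an asymptotic formula for a truncated integral, which is proved in \S\ref{sec_proof}. Examples are given in \S\ref{sec_examples}, and Corollary \ref{cor_general} is proved in \S\ref{sec_general}.

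\section{Notation}\label{sec_notation}
\subsection{Basic notation}
Let $d=[F:\Q]$. Fix a minimal parabolic $F$-subgroup $P_0=M_0U_0$ and a maximal compact subgroup $\cpt=\prod\cpt_v$ which is admissible relative to $M_0$ \cite[\S1]{Ar81}. We use Arthur's notation $\LLL$, $\FFF$, $\LLL(M)$, $\FFF(M)$, $\PPP(M)$, $\aaa_M^G$, $H_P$, $\Delta_0^Q$, $\widehat\Delta_0^Q$, $\hat\tau_P^Q$, and write $\FFF_\std$ for the set of standard parabolic subgroups. For $\alpha\in\Delta_0$ let $P_\alpha$ be the corresponding standard maximal parabolic subgroup and $\varpi_\alpha$ the fundamental weight, with coroots normalised by $\alpha(\alpha^\vee)=2$. Then $\chi_{P_\alpha}$ is a positive multiple of $\varpi_\alpha$. Define $\rho^\vee\in\aaa_0^G$ by $\alpha(\rho^\vee)=1$ for all $\alpha\in\Delta_0$. Let $\BBB$ be the variety of all conjugates of the groups $P_\alpha$. If $P$ is conjugate to $P_\alpha$, then $e_P=\chi_{P_\alpha}(\rho^\vee)$.

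Embed $G$ into a general linear group so that $\cpt_\fin$ consists of integral matrices. Let $\cpt_v(i)\subseteq\cpt_v$ be the principal congruence subgroup modulo the $i$-th power of the maximal ideal. A function $f\in C_c^\infty(G(\A))$ has \emph{level} $m\in\Z_{\geq1}$ if it is right invariant under all $k\in\cpt_\fin$ with $k\equiv1\bmod m$. Let $\|f\|$ be the sum of the supremum norms of $f$ and of its first derivatives along a fixed basis of $\ggG(F_\infty)$. A function $f$ on $G(F_S)$ is identified with $f\otimes\One_{\cpt^S}$.

The set $S_0$ contains the archimedean places and at least one finite place. We shall meet finitely many conditions, independent of $S$ and $u$, which hold at almost all places. We assume that they hold outside $S_0$, for all $M\in\LLL$ in place of $G$ and all classes. The letters $B,C,c$ denote positive constants which may change from line to line. Neither they nor the implied constants depend on $S$, $u$, $v$, or the parameters $y,t,\eps,m$ below.

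\subsection{Measures}\label{sec_measures}
The groups $\cpt_v$ and the quotients $U_P(F)\backslash U_P(\A)$ have volume one. The Haar measures on $G(\A)$ and its Levi subgroups are related by the Iwasawa decomposition, and the subspaces of $\aaa_0$ carry the measures of a $W^G$-invariant inner product. Measures on the $F_S$-points of $G$, $M$ and $U_P$ are fixed by giving the intersection with $\cpt^S$ volume one.

In \eqref{zeta}, the measure on the unimodular group $G_\gamma(F_S)$ is the one for which
\[
J_G^G(u,f)=\int_{G_\gamma(F_S)\backslash G(F_S)}f(g^{-1}\gamma g)\,dg .
\]
The Haar measures on $G_\gamma(\A^S)$ and $\aaa_\gamma$ are arbitrary. Together these determine the measure on $G_\gamma(\A)^1$, and the arbitrary choices cancel.

\subsection{Heights and their deformations}
Let $T_0\in\aaa_0^G$ be the point of \cite[Lemma 1.1]{Ar81}, so that $H_0(w_s)=T_0-sT_0$ if $w_s\in G(F)$ represents $s\in W^G$. For each $\alpha$ fix $0\neq w_\alpha\in\ell_{P_\alpha}(F)$. Equip the lines $\ell_P(F_v)$, $P\in\BBB(F_v)$, with $\cpt_v$-invariant norms such that $\|w_\alpha\|_v=1$ for finite $v$ and $\sum_{v\mid\infty}\log\|w_\alpha\|_v=\chi_{P_\alpha}(T_0)$. Outside $S_0$ these are the norms of the introduction. They extend to $\ell_P(\bar F_v)$ by homogeneity.

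A \emph{deformation} is a family $y=(y_v)$ of smooth functions $y_v:\BBB(F_v)\to\R$, locally constant for finite $v$ and zero for $v\notin S$. Put $|y|=\sum_v\sup|y_v|$ and
\[
\|w\|_v^y=e^{y_v(P)}\|w\|_v\qquad(w\in\ell_P).
\]
For $t\in\R$ let $y+t$ be obtained by adding the function $P\mapsto te_P$ at one fixed archimedean place.

For $Q\in\FFF$ and $g\in G(\A)$ define $Y_Q(g)\in\aaa_Q^G$ by
\[
\chi_R(Y_Q(g))=\sum_vy_v(g_v^{-1}Rg_v)\quad\text{for all maximal }R\supseteq Q.
\]
This function is left $Q(\A)$-invariant, and $Y_{Q'}$ is the projection of $Y_Q$ if $Q'\supseteq Q$.

The height of a maximal parabolic $F$-subgroup $P$ is
\[
h_P^y(g)=-\sum_v\log\|g_v^{-1}w\|_v^y,\qquad 0\neq w\in\ell_P(F).
\]
By the product formula it does not depend on $w$. For $\delta\in G(F)$ and maximal $R\in\FFF$ we have
\begin{equation}\label{height}
h^y_{\delta^{-1}R\delta}(g)=\chi_R\big(H_R(\delta g)-T_0-Y_R(\delta g)\big).
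\end{equation}
For standard $R$ this is the Iwasawa decomposition, and the general case follows from the definition of $T_0$.

\subsection{Combinatorial functions}\label{sec_comb}
Let $\Gamma_Q(H,Y)$ be the function $\Gamma'_Q$ of \cite[\S2]{Ar81}. It is bounded, depends only on the projections $H_Q,Y_Q$ to $\aaa_Q^G$, vanishes unless $\|H_Q\|\ll\|Y_Q\|$, and satisfies
\[
\hat\tau_P(H-Y)=\sum_{Q\supseteq P}(-1)^{\dim\aaa_Q^G}\hat\tau_P^Q(H)\Gamma_Q(H,Y).
\]
Let $\psi^Q=\sum_{P_0\subseteq P\subseteq Q}(-1)^{\dim\aaa_P^Q}\hat\tau_P^Q$. This is the characteristic function of the set where all $\varpi\in\widehat\Delta_0^Q$ are $\leq0$. It follows that
\begin{equation}\label{gamma}
\psi^G(H-Y)=\sum_{Q\in\FFF_\std}\psi^Q(H)\,\Gamma_Q(H,Y).
\end{equation}
For $Q\in\FFF$ and $l\in M_Q(\A)$ put
\[
f_{Q,y}(l)=\delta_Q(l)^{1/2}\int_\cpt\int_{U_Q(\A)}f(k^{-1}lnk)\int_{\aaa_Q^G}\Gamma_Q(H,Y_Q(k))\,dH\,dn\,dk .
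\]
The usual constant term $f^{(Q)}$ is the same expression without the integral over $H$.

Let $M\in\LLL$, and let $z=(z_R)$ be a tuple of real numbers indexed by the maximal $R\in\FFF(M)$. For $P\in\PPP(M)$ define $Z_P\in\aaa_M^G$ by $\chi_R(Z_P)=z_R$ for $R\supseteq P$. The functions $e^{\lambda(Z_P)}$ form a $(G,M)$-family. Let $V_M(z)$ be the number attached to it in \cite[\S6]{Ar81}. Then $V_M$ is a homogeneous polynomial of degree $\dim\aaa_M^G$, with $V_G=1$. It is invariant under translation by the \emph{trivial} tuples $(\chi_R(H))_R$, $H\in\aaa_M$. We write $e$ for the tuple $(e_R)$.

\section{Unipotent conjugacy classes and orbital integrals}\label{sec_classes}
\subsection{Induced classes}\label{sec_induced}
Let $P=MU$ be a parabolic subgroup, $\WWW\subseteq M$ a geometric unipotent class, and suppose that $\WWW$ induces to $\VVV$. By \cite{LS79}, induction is transitive and depends only on $(M,\WWW)$. Moreover:
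\begin{itemize}
\item $\dim\VVV=\dim\WWW+2\dim U$;
\item $\VVV\cap\WWW U$ is a single $P$-conjugacy class, open and dense in $\WWW U$;
\item $G_x\subseteq P$ for every $x\in\VVV\cap\WWW U$.
\end{itemize}
The first property gives $\VVV\cap\overline\WWW U=\VVV\cap\WWW U$. By the second, $P$ is inducing for $x\in P$ exactly when the class of $x$ is induced from that of its image in $M$. The last two show that each $x$ has only finitely many inducing parabolic subgroups.

For $M\in\LLL$ let $\Ufrak_S^M$ be the set of $M(F_S)$-conjugacy classes of those unipotent elements of $M(F)$ whose geometric class induces to $\VVV$. For $u'\in\Ufrak_S^M$ and $P_1\in\PPP(M)$, the functional $f\mapsto J_M^M(u',f^{(P_1)})$ is an invariant measure. Its restriction to the $G(F_S)$-class of $u\in\Ufrak_S^G$ is therefore $\nu(u',u)J_G^G(u,\cdot)$ for a number $\nu(u',u)\geq0$. For $M=G$ this number is the Kronecker symbol.

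\subsection{Unipotent orbital integrals}\label{sec_arthur}
Put $k(g)=\sum_{\gamma\in\VVV(F)}f(g^{-1}\gamma g)$, and let $F^Q(g,T)$ be the truncation function of \cite[\S6]{Ar78}. By \cite[Theorem 4.2]{Ar85} there is a polynomial $J_\VVV^T(f)$ in $T$ such that
\begin{equation}\label{arthur_asymp}
\int_{G(F)\backslash G(\A)^1}F^G(g,T)k(g)\,dg-J^T_\VVV(f)\longrightarrow0\qquad(T=T_0+t\rho^\vee,\ t\to\infty).
\end{equation}
By \cite[Theorem 8.1 and its corollaries]{Ar85}, the value $J_\VVV=J_\VVV^{T_0}$ satisfies
\begin{equation}\label{fine}
J_\VVV(f)=\sum_{M\in\LLL}\frac{|W^M|}{|W^G|}\sum_{u'\in\Ufrak_S^M}a^M(u',S)J_M^G(u',f),\qquad f\in C_c^\infty(G(F_S)).
\end{equation}
For $L\in\LLL$ we write $J_\VVV^{L,T}$ and $J^L_\VVV$ for the sum of the corresponding distributions of $L$ over all classes which induce to $\VVV$.

We next recall from \cite[\S\S3--5]{Ar88} the construction of $J_M^G(u',f)$. Let $\WWW$ be the geometric class of $u'\in\Ufrak_S^M$. Then
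\begin{equation}\label{limit}
\begin{gathered}
J_M^G(u',f)=\lim_{a\to1}\sum_{L\in\LLL(M)}r_M^L(a)J_L^G(au',f),\\
J_L^G(au',f)=|D(a)|^{1/2}\int_{M_{u'}(F_S)\backslash G(F_S)}f(g^{-1}au'g)v_L(g)\,dg ,
\end{gathered}
\end{equation}
where $a\in A_M(F_S)$ is regular. The weight $v_L(g)$ comes from the $(G,M)$-family $e^{-\lambda(H_P(g))}$, and $r_M^L(a)$ from a family $e^{\lambda(X_P(a))}$ which depends on $\WWW$.

Fix $P_1=MU_1\in\PPP(M)$. For regular $a$, $x\in\WWW$ and $\pi\in xU_1$, define $n\in U_1$ by $a\pi=n^{-1}axn$. For maximal $R\in\FFF(M)$ fix $0\neq\phi_R\in\ell_R(F)$; it has norm one outside $S_0$. The result of \cite[\S\S3--4]{Ar88} that we need is the following. There is $r_R\in F[A_M]$, with $\log|r_R(a)|_S=\chi_R(X_P(a)-X_{P_1}(a))$ for all $P\subseteq R$, such that
\[
W_R(a,\pi)=r_R(a)\,n^{-1}\phi_R
\]
extends to an $F$-morphism on $A_M\times\WWW U_1$ which does not vanish identically at $a=1$.

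For $l\in M$ and $n_1\in U_1$ the definition gives
\[
W_R(a,l^{-1}\pi l)=\chi_R(l)\,l^{-1}W_R(a,\pi),\qquad W_R(a,a^{-1}n_1^{-1}a\pi n_1)=n_1^{-1}W_R(a,\pi).
\]
Regarding $\chi_R|_M$ as a character of $P_1$, we get
\begin{equation}\label{equivariance}
W_R(1,p^{-1}\pi p)=\chi_R(p)\,p^{-1}W_R(1,\pi),\qquad p\in P_1 .
\end{equation}
Hence $W_R(1,\cdot)$ has no zero on the $P_1$-class $\VVV\cap\WWW U_1$. Fix a rational point $\pi_0$ of this class; one exists because $U_1(F)$ is Zariski dense in $U_1$. The union of the lines $\ell_P$, $P\in\BBB$, is closed, so $W_R(1,\pi_0)$ spans $\ell_{\tilde R}$ for some $\tilde R\in\BBB(F)$. By \eqref{equivariance}, $\tilde R$ contains $G_{\pi_0}$.

\subsection{Frames}\label{sec_frames}
Consider all pairs $(x,P)\in\VVV\times\BBB$ such that either $P$ is inducing for $x$, or $(x,P)$ is conjugate to one of the finitely many pairs $(\pi_0,\tilde R)$ obtained above as $M,\WWW,R$ vary. They form a Galois stable finite union of $G$-orbits. Let $\EEE(x)$ be its fibre over $x$. This is a finite set of parabolic subgroups containing $G_x$.

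Let $E$ be $\bar F$ or $\bar F_v$. A \emph{frame} at $x\in\VVV(E)$ is a family of non-zero vectors $w_P\in\ell_P(E)$, $P\in\EEE(x)$. Two frames are \emph{equivalent} if they differ by factors $\zeta_P\chi_P(z)$, with roots of unity $\zeta_P$ and $z\in G_x(E)$.

\begin{lemma}\label{lem_frame}
There is an equivalence class of frames at $u_0$ over $\bar F$ which is fixed by $G_{u_0}^+(\bar F)$ and by $\Gal(\bar F/F)$.
\end{lemma}
\begin{proof}
The group $(\bar F^\times)^{\EEE(u_0)}$ modulo torsion is a $\Q$-vector space. The image of $G_{u_0}$ under $(\chi_P)_P$ is a torus, so its $\bar F$-points are divisible and give a subspace. Thus the equivalence classes of frames form an affine space over $\Q$. The group $G^+_{u_0}(\bar F)\rtimes\Gal(\bar F/F)$ acts on it by affine maps. The orbits are finite, since $G_{u_0}(\bar F)$ acts trivially and every frame is defined over a finite extension. The barycentre of an orbit is a fixed point.
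\end{proof}

Fix such a class. Conjugation and the $F$-embeddings $\iota:\bar F\to\bar F_v$ carry it to a single equivalence class of frames at every $x\in\VVV(E)$. We call these frames \emph{good}.

The vectors $w_P$ chosen in the introduction differ from those of a good frame by finitely many algebraic numbers, which are units outside $S_0$. We may therefore assume that the $w_{\gamma,P}$ belong to a good frame at $\gamma$. A change of $\eta$ then only translates the variable $H$ in \eqref{zeta}, so $\xi^S(u,s)$ is well defined.

For a deformation $y$ and $x\in\VVV(F_v)$ put
\[
b_v^y(x)=\inf_{w}\ \max_{P\in\EEE(x)\cap\BBB(F_v)}\big|\log\|w_P\|_v^y\big|,
\]
where $w$ runs over the good frames at $x$ and an empty maximum is zero. This function is continuous, and $b_v^0$ is invariant under conjugation by $\cpt_v$. For $x\in\VVV(F_S)$ put $b^y(x)=\sum_{v\in S}b_v^y(x_v)$. Distances between tuples will be measured in the maximum norm.

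\begin{lemma}\label{lem_weights}
Let $M,\WWW,P_1$ be as in \S\ref{sec_arthur}, $\pi\in(\VVV\cap\WWW U_1)(F_S)$ and $k\in\cpt_S$. The tuple
\[
\Big(\sum_{v\in S}\log\|k_v^{-1}W_R(1,\pi_v)\|_v^y\Big)_R
\]
has distance at most $b^y(k^{-1}\pi k)$ from the space of trivial tuples.
\end{lemma}
\begin{proof}
Fix a good frame $w^0$ at $\pi_0$ over $\bar F$, and write $W_R(1,\pi_0)=c_Rw^0_{\tilde R}$. The numbers $c_R\in\bar F^\times$ are units outside $S_0$. Let $v\in S$, fix $\iota:\bar F\to\bar F_v$, and write $\pi_v=p^{-1}\pi_0p$ with $p\in P_1(\bar F_v)$. Then $w=(pk_v)^{-1}\iota(w^0)$ is a good frame at $x_v=k_v^{-1}\pi_vk_v$. By \eqref{equivariance},
\[
k_v^{-1}W_R(1,\pi_v)=\chi_R(p)\,\iota(c_R)\,w_{R'},\qquad R'=(pk_v)^{-1}\tilde R\,pk_v .
\]
The group $R'$ is defined over $F_v$, since the left hand side is. We may multiply $p$ on the left by any element of $G_{\pi_0}(\bar F_v)\subseteq P_1(\bar F_v)$, and then $w$ runs through all good frames at $x_v$, up to roots of unity. The tuple $(\log|\chi_R(p)|_v)_R$ is trivial. Therefore
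\[
\big(\log\|k_v^{-1}W_R(1,\pi_v)\|_v^y-\log|\iota(c_R)|_v\big)_R
\]
has distance at most $b_v^y(x_v)$ from the trivial tuples. Now average over $\iota$ and sum over $v\in S$. The terms containing $c_R$ cancel by the product formula.
\end{proof}

\subsection{Invariant measures}
Choose an $\mathfrak{sl}_2$-triple over $F$ containing $\log u_0$. Let $\ggG=\bigoplus\ggG_i$ be its grading, fix $F$-bases of the $\ggG_i$, and put $\vvv=\bigoplus_{i\geq2}\ggG_i$. For $X\in\vvv$ with component $X_2\in\ggG_2$, let $\varphi_i(X)$ be the determinant of $(\ad X_2)^i:\ggG_{-i}\to\ggG_i$, and put $\varphi=\varphi_1\varphi_2$. The points of $\VVV(F_v)$ are the $\cpt_v$-conjugates of the elements $\exp X$ with $X\in\vvv(F_v)$ and $\varphi(X)\neq0$. By \cite{Ra72},
\begin{equation}\label{rao}
\mu_v(f)=\int_{\cpt_v}\int_{\vvv(F_v)}f(k^{-1}\exp(X)k)\,|\varphi_1(X)|_v^{1/2}\,dX\,dk
\end{equation}
is a $G(F_v)$-invariant measure on $\VVV(F_v)$. For finite $v$ we give $\vvv(\OOO_v)$ volume one. From now on $J_G^G(u,\cdot)$ is the restriction of $\prod_{v\in S}\mu_v$ to the class of $u$. For $v\notin S_0$ the $\varphi_i$ have integral coefficients, and $\exp X\in\cpt_v$ if and only if $X\in\vvv(\OOO_v)$. In particular $\mu_v(\cpt_v)\leq1$.

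\begin{lemma}\label{lem_uniform}
There is an integer $j_0\geq1$ such that the following holds for almost all $v$, and thus for $v\notin S_0$.
\begin{enumerate}[label=(\roman*)]
\item Every $G(F_v)$-class in $\VVV(F_v)$ contains a point $x=\exp X$, with $X\in\vvv(\OOO_v)$ and $\val\varphi(X)<j_0$, for which there is $1\leq i\leq j_0$ with these two properties: the $\cpt_v(i)$-orbits of the members of $\EEE(x)\cap\BBB(F_v)$ are pairwise disjoint, and every point of $\overline\VVV(F_v)\cap x\cpt_v(j_0)$ is $\cpt_v(i)$-conjugate to $x$.
\item If $X\in\vvv(\OOO_v)$ and $\val\varphi(X)\leq n$, then $b_v^0(\exp X)\ll(1+n)\log q_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi(n,j)$ be a first order formula in the language of valued fields, with coefficients in $F$ and free variables $n,j$ in the value group. Suppose that for almost all $v$ and every $n\geq0$ it holds in $F_v$ for some $j\geq1$. We claim that for almost all $v$ one can take $j\leq C(1+n)$.

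By Pas's theorem \cite[Theorem 4.1]{Pa89}, the quantifiers over the field can be eliminated, uniformly for almost all $v$. The finitely many non-zero constants from $F$ which then occur are units at almost all places. So $\Phi$ becomes a Boolean combination of Presburger formulas in $(n,j)$, independent of $v$, and statements about the residue field which do not involve $(n,j)$. Hence $\Phi$ defines only finitely many subsets of $\Z^2$ as $v$ varies, all of them Presburger sets. For each of these the least admissible $j$ is a Presburger function of $n$, and so grows at most linearly. This proves the claim.

Statement (i), with $j$ in place of $j_0$, is such a formula, and it remains true when $j$ increases. For a fixed $v$ it holds for large $j$. Indeed, there are finitely many classes, each is open in $\overline\VVV(F_v)$, the orbit maps are open, and $X$ can be made integral by the cocharacter of the grading. This proves (i).

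For (ii), let $\Phi(n,j)$ say that for every $X$ as in (ii) there is $\eta\in G(\bar F_v)$ with $\exp X=\eta u_0\eta^{-1}$ such that all entries of $\eta^{\pm1}$ have absolute value at most $q_v^j$. By quantifier elimination for algebraically closed valued fields, this is a first order statement about $F_v$. For fixed $v$ and $n$ it holds for large $j$, because the points $\exp X$ form a compact subset of $\VVV(F_v)$, which meets only finitely many $\cpt_v$-orbits. So it holds with $j\leq C(1+n)$. Now apply $\eta$ to a fixed good frame at $u_0$, whose vectors have maximum norm one at almost all places.
\end{proof}

\begin{lemma}\label{lem_measure}
Let $v\notin S_0$, let $\CCC\subseteq\VVV(F_v)$ be a $G(F_v)$-class, and let $x\in\CCC$ be as in Lemma \ref{lem_uniform}(i). Then
\[
\mu_v(\CCC\cap\cpt_v)\geq\mu_v(x\cpt_v(j_0))\geq q_v^{-B},\qquad
\int_{\CCC\cap\cpt_v}b_v^0\,d\mu_v\ll\mu_v(\CCC\cap\cpt_v)\log q_v .
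\]
\end{lemma}
\begin{proof}
For the lower bound, restrict \eqref{rao} to $k\in\cpt_v(j_0)$ and to the ball of radius $q_v^{-j_0}$ around $\log x$. On this ball $|\varphi_1|_v\geq|\varphi|_v>q_v^{-j_0}$.

For the second bound we may assume that $\varphi$ has degree $D\geq1$. After a linear change of variables over $F$, it is a constant multiple of a polynomial which is monic of degree $D$ in the first variable. If $\val\varphi(X)\geq n$, that variable lies within $q_v^{-n/D}$ of one of $D$ roots. So these $X\in\vvv(\OOO_v)$ have measure at most $Dq_v^{-n/D}$. By Lemma \ref{lem_uniform}(ii), the mean of $b_v^0/\log q_v$ on $\CCC\cap\cpt_v$ is
\[
\ll\sum_{n\geq0}\min\big(1,Dq_v^{B-n/D}\big)\ll1.\qedhere
\]
\end{proof}

\subsection{Special test functions}
\begin{lemma}\label{lem_test}
For $S\supseteq S_0$ and $u\in\Ufrak_S^G$ there are a deformation $y$ with $|y|\ll\log N_S$ and non-negative functions $f_\eps=\prod_{v\in S}f_v\in C_c^\infty(G(F_S))$, $0<\eps\leq1$, such that:
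\begin{enumerate}[label=(\roman*)]
\item $\supp f_v\cap\overline\VVV(F_v)$ lies in the $G(F_v)$-class of $u$, and $J_G^G(u,f_\eps)=1$;
\item $b^y\leq\eps$ on $\supp f_\eps\cap\VVV(F_S)$;
\item $f_\eps$ has level at most $N_S^B$, satisfies $\|f_\eps\|\leq(N_S/\eps)^B$, and is supported in the product of a fixed compact subset of $G(F_{S_0})$ with $\cpt_{S\setminus S_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v\in S\setminus S_0$, and take $x$ and $i$ from Lemma \ref{lem_uniform}(i) for the class of $u$. By part (ii) of that lemma there is a good frame $w$ at $x$ with $\log\|w_P\|_v=O(\log q_v)$ for all $P\in\EEE(x)\cap\BBB(F_v)$. Let $y_v$ be $-\log\|w_P\|_v$ on the $\cpt_v(i)$-orbit of each such $P$, and zero elsewhere. Then $b_v^y$ vanishes at all $\cpt_v(i)$-conjugates of $x$. Let $f_v$ be the characteristic function of $x\cpt_v(j_0)$ divided by $\mu_v(x\cpt_v(j_0))$. By Lemma \ref{lem_measure}, $f_v\leq q_v^B$.

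At the places $v\in S_0$ there are only finitely many classes in all. In each of them fix a point $x$, a good frame $w$, and a function $y_v$ with $\|w_P\|_v^y=1$ for the finitely many $P\in\EEE(x)\cap\BBB(F_v)$. The orbit map is a submersion onto an open subset of $\overline\VVV(F_v)$. Hence, near $x$, the function $b_v^y$ vanishes if $v$ is finite, and is bounded by a multiple of the distance to $x$ if $v$ is archimedean. In the first case let $f_v$ be a multiple of the characteristic function of a small fixed neighbourhood. In the second case take a bump function of radius $\eps/C$. Normalise by $\mu_v(f_v)=1$.
\end{proof}

\section{Estimates for orbital integrals}\label{sec_orbital}
We first evaluate the deformed weighted orbital integrals on the special test functions.

\begin{lemma}\label{lem_local}
Let $y,f_\eps$ be as in Lemma \ref{lem_test}, and let $M\in\LLL$, $u'\in\Ufrak_S^M$, $t\geq1$. Then
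\[
\sum_{Q\in\FFF(M)}J_M^{M_Q}\big(u',(f_\eps)_{Q,y+t}\big)=\nu(u',u)\big(V_M(e)+O(\eps)\big)\,t^{\dim\aaa_M^G},
\]
with no error term if $M=G$.
\end{lemma}
\begin{proof}
Write $f=f_\eps$, and let $Y_Q$ belong to the deformation $y+t$. Insert the definition \eqref{limit} for each $M_Q$. By the Iwasawa decomposition for $Q$, as in \cite[Lemma 8.2]{Ar81}, the term $J_L^{M_Q}(au',f_{Q,y+t})$ is the orbital integral of $f$ at $au'$ with weight
\[
v_L^Q(g)\int_{\aaa_Q^G}\Gamma_Q(H,Y_Q(g))\,dH .
\]
We sum over $Q\in\FFF(L)$, multiply by $r_M^L(a)$ and sum over $L$, using the product formulas for $(G,M)$-families \cite[Lemma 6.3, Corollary 6.5]{Ar81}. The result is the orbital integral of $f$ at $au'$ whose weight belongs to the family
\[
\exp\lambda\big(X_P(a)-H_P(g)+Y_P(g)\big),\qquad P\in\PPP(M).
\]
Write $g=lnk$ with $l\in M(F_S)$, $n\in U_1(F_S)$, $k\in\cpt_S$. Put $x=l^{-1}u'l$, and replace the variable $n$ by $\pi=a^{-1}n^{-1}axn$. The Jacobian cancels $|D(a)|^{1/2}$ up to a factor which tends to $1$. By \eqref{height} and the translation invariance of $V_M$, the weight is $V_M(z(a,\pi,k)+te)$, where
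\[
z_R(a,\pi,k)=\sum_{v\in S}\log\|k_v^{-1}W_R(a_v,\pi_v)\|_v^y .
\]
So the left hand side of the lemma equals
\[
\lim_{a\to1}\int_{\cpt_S}\int f(k^{-1}a\pi k)\,V_M\big(z(a,\pi,k)+te\big)\,d\pi\,dk ,
\]
where $\pi$ runs over the product of the $M(F_S)$-class of $u'$ with $U_1(F_S)$.

Choose compact neighbourhoods of the sets $\supp f_v$ which do not meet $\overline\VVV\setminus\VVV$. For $a$ near $1$, only those $\pi\in(\overline\WWW U_1)(F_S)$ contribute which are $\cpt_S$-conjugate into these neighbourhoods. By \S\ref{sec_induced} they form a compact subset of $(\VVV\cap\WWW U_1)(F_S)$. There the $W_R(a_v,\pi_v)$ are continuous and non-zero for $a$ near $1$, so we may put $a=1$ under the integral. By Lemma \ref{lem_weights}, the weight is then $(V_M(e)+O(\eps))t^{\dim\aaa_M^G}$ on the support of the integrand. The remaining integral is $J_M^M(u',f^{(P_1)})=\nu(u',u)$.
\end{proof}

We now turn to global orbital integrals. For $t\geq0$ let $A^S(u,t)\in[0,\infty]$ be the expression \eqref{zeta} with $e^{-sh_\gamma}$ replaced by the characteristic function of the set $h_\gamma\leq t$. It is non-decreasing in $t$. Define
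\[
I^t(f,y)=\int_{G(F)\backslash G(\A)^1}\ \sum_{\gamma\in\VVV(F)}f(g^{-1}\gamma g)\prod_{P\in\PPP_\gamma}\One\big[h_P^y(g)\leq te_P\big]\,dg .
\]

\begin{lemma}\label{lem_unfold}
Let $f\geq0$ be a measurable function on $\VVV(F_S)$ which vanishes outside the set of those $x$ in the class of $u$ that satisfy $b^y(x)\leq b$. Then for $t\geq b$
\[
J_G^G(u,f)\,A^S(u,t-b)\leq I^t(f,y)\leq J_G^G(u,f)\,A^S(u,t+b).
\]
\end{lemma}
\begin{proof}
For $z\in G_\gamma(\A)$ and $P\in\PPP_\gamma$ we have $h_P^y(zg)=\log|\chi_P(z)|+h_P^y(g)$. Unfolding shows that $I^t(f,y)$ is the sum over the $G(F)$-classes $\gamma$ in $u$ of
\[
\frac{\vol(G_\gamma(F)\backslash G_\gamma(\A)^1)}{[G^+_\gamma(F):G_\gamma(F)]}\int_{G_\gamma(\A)\backslash G(\A)}f(g^{-1}\gamma g)\int_{\aaa_\gamma^G}\prod_{P\in\PPP_\gamma}\One\big[\chi_P(H)+h_P^y(g)\leq te_P\big]\,dH\,dg .
\]
By the product formula,
\[
h_P^y(g)=h_{\gamma,P}(g^S)-\sum_{v\in S}\log\|g_v^{-1}w_{\gamma,P}\|_v^y ,
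\]
where each term of the sum is averaged over the embeddings $\iota$. For every $\iota$, the vectors $g_v^{-1}\iota(w_{\gamma,P})$ belong to a good frame at $g_v^{-1}\gamma g_v$. Passing to another good frame changes the logarithms of their norms by $\log|\chi_P(z)|_v$ with $z\in G_\gamma(\bar F_v)$. This equals $\chi_P(H')$ for some $H'\in\aaa_\gamma^G$ independent of $P$. Hence, if $f(g^{-1}\gamma g)\neq0$, there is $H''\in\aaa_\gamma^G$ such that
\[
|h_P^y(g)-h_{\gamma,P}(g^S)-\chi_P(H'')|\leq b\leq be_P\qquad(P\in\PPP_\gamma).
\]
Translate $H$ by $H''$. The integral over $H$ is then enclosed between the corresponding integrals in $A^S(u,t-b)$ and $A^S(u,t+b)$. These do not depend on $g_S$, and the integral over $g_S$ gives $J_G^G(u,f)$.
\end{proof}

\section{Reduction theory}\label{sec_reduction}
As in \cite[\S6]{Ar78}, fix a compact set $\omega\subseteq P_0(\A)^1$ and $T_1\in\aaa_0^G$ such that $G(\A)^1=Q(F)\Sie^Q$ for all $Q\in\FFF_\std$. Here $\Sie^Q$ is the set of $g=pak$ with $p\in\omega$, $k\in\cpt$, $a\in A_0^{G,\infty}$ and $\alpha(H_0(a)-T_1)>0$ for $\alpha\in\Delta_0^Q$. Put $\Sie=\Sie^G$. By definition, $F^Q(\cdot,T)$ is the characteristic function of the set of $Q(F)$-translates of those $g\in\Sie^Q$ with $\psi^Q(H_0(g)-T)=1$.

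Throughout this section $H=H_0(g)$ and $\delta_0(g)=\delta_{P_0}(a)$. For $g\in\Sie$ the element $a^{-1}g$ lies in a fixed compact set. The Iwasawa decomposition gives, for $\Phi\geq0$,
\begin{equation}\label{siegel}
\int_\Sie\Phi(H_0(g))\,\delta_0(g)\,dg\ll\int_{\aaa_0^G}\Phi(H)\,dH .
\end{equation}
We also need the inequality
\begin{equation}\label{bruhat}
\varpi_\alpha(H_0(\delta g))\leq\varpi_\alpha(H)-\alpha(H)+C\qquad(g\in\Sie,\ \delta\in G(F)\setminus P_\alpha(F)).
\end{equation}
To see this, let $\delta$ lie in the Bruhat cell of $s\in W^G$. Then $\varpi_\alpha(H_0(\delta g))\leq\varpi_\alpha(sH)+C$, because $\varpi_\alpha(H_0(w_sn))$ is bounded above for $n\in U_0(\A)$. Since $s$ does not fix $\varpi_\alpha$, the form $\varpi_\alpha-\alpha-s^{-1}\varpi_\alpha$ is a non-negative combination of simple roots, and so is bounded below on $\Sie$.

Let $F^y(g,t)$ be the characteristic function of the set of $g$ with $h_P^y(g)\leq te_P$ for \emph{all} maximal parabolic $F$-subgroups $P$. It is left $G(F)$-invariant.

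\begin{lemma}\label{lem_trunc}
Let $t\geq C(1+|y|)$ with $C$ large, and put $T=T_0+t\rho^\vee$.
\begin{enumerate}[label=(\roman*)]
\item For $g\in\Sie$ we have $F^y(g,t)=\psi^G(H-T-Y_{P_0}(g))$. For $g\in\Sie^Q$ we have $F^Q(g,T)=\psi^Q(H-T)$.
\item If $g\in\Sie$ and $F^y(g,t)=0$, there is $\alpha\in\Delta_0$ with $h^y_{P_\alpha}(g)>te_{P_\alpha}$ and $\alpha(H)\gg t+\|H\|$.
\item If $g\in\Sie^Q$ and $F^Q(g,T)\Gamma_Q(H-T,Y_Q(g))\neq0$, then $g\in\Sie$, $\|H\|\ll t$, and $\alpha(H)\geq t/2$ for all $\alpha\in\Delta_0\setminus\Delta_0^Q$.
\item For all $g\in G(\A)^1$,
\[
F^y(g,t)=\sum_{Q\in\FFF_\std}\ \sum_{\delta\in Q(F)\backslash G(F)}F^Q(\delta g,T)\,\Gamma_Q\big(H_0(\delta g)-T,Y_Q(\delta g)\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $T'=T+Y_{P_0}(g)$, so that $\alpha(T')\geq t/2$ for all $\alpha\in\Delta_0$.

(i) By \eqref{height}, the equation $\psi^G(H-T')=1$ expresses the height conditions for the standard $P$. Suppose that it holds. The form $\varpi_\alpha-\alpha/2$ is a non-negative combination of fundamental weights, and $\alpha(H)$ is bounded below. So \eqref{bruhat} gives, for $\delta\notin P_\alpha(F)$,
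\[
\varpi_\alpha(H_0(\delta g))\leq(\varpi_\alpha-\alpha/2)(T')+O(1)\leq\varpi_\alpha(T)-t/2+O(1+|y|).
\]
Hence the height conditions hold for all other $P$ as well. The same argument for $M_Q$, with $y=0$, shows that $\psi^Q(H-T)=1$ implies $\psi^Q(H_0(\delta g)-T)=1$ for all $\delta\in Q(F)$, if $g\in\Sie^Q$. This gives the second assertion.

(ii) Let $\theta$ be the maximum of $\varpi_\beta(H-T')/\varpi_\beta(\rho^\vee)$ over $\beta\in\Delta_0$, attained at $\alpha$. By (i) it is positive, so $P_\alpha$ violates the height condition. We have
\[
H-T'=\theta\rho^\vee-\sum_{\beta\neq\alpha}c_\beta\beta^\vee,\qquad c_\beta\geq0,
\]
and hence $\alpha(H)\geq t/2+\theta$. On the other hand $-C\leq\varpi_\beta(H)\ll t+\theta$ for all $\beta$, so that $\|H\|\ll t+\theta$.

(iii) Here $H-T$ is the sum of a vector of norm $O(|y|)$ and a non-positive combination of the coroots of $\Delta_0^Q$. This gives the lower bound for $\alpha(H)$, hence $g\in\Sie$. It also gives $\varpi_\beta(H)\ll t$ for all $\beta$.

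(iv) We may take $g\in\Sie$. In a non-zero term, choose $\delta$ with $\delta g\in\Sie^Q$. By (iii), $\delta g\in\Sie$ and $\alpha(H_0(\delta g))\geq t/2$ for $\alpha\notin\Delta_0^Q$. If $\delta\notin P_\alpha(F)$ for such an $\alpha$, then adding \eqref{bruhat} for $(g,\delta)$ and for $(\delta g,\delta^{-1})$ gives $\alpha(H)+\alpha(H_0(\delta g))\leq O(1)$, which is impossible. Thus $\delta\in Q(F)$, and the assertion follows from (i) and \eqref{gamma}.
\end{proof}

For a proper standard parabolic subgroup $Q$ put
\[
k_Q(g)=\sum_{\gamma}\int_{U_Q(\A)}f(g^{-1}\gamma ng)\,dn,\qquad D_Q(g)=\min_{\alpha\in\Delta_0\setminus\Delta_0^Q}e^{\alpha(H)/d},
\]
where $\gamma$ runs over the unipotent elements of $M_Q(F)$ whose class induces to $\VVV$. Put $k_G=k$.

\begin{lemma}\label{lem_count}
Let $\Xi\subseteq G(\A)$ be compact and $g\in\Sie$. The following holds with constants depending on $\Xi$.
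\begin{enumerate}[label=(\roman*)]
\item The number of unipotent $\gamma\in G(F)$ with $g^{-1}\gamma g\in\Xi$ for which $Q$ is not inducing is $\ll\delta_0(g)/D_Q(g)$.
\item If $f$ is supported in $\Xi$ and has level $m$, then $k(g)-k_Q(g)\ll m\|f\|\,\delta_0(g)/D_Q(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $D=D_Q(g)$. If $g^{-1}\gamma g\in\Xi$, then $\Ad(a)^{-1}\log\gamma$ lies in a fixed compact subset of $\ggG(\A)$. Hence $\log\gamma$ lies in a fixed lattice $\Lambda\subseteq\ggG(F)$ with a $\Z$-basis of weight vectors, and its coordinates of weight $\beta$ are $\ll e^{\beta(H)/d}$. This box contains $\ll\delta_0(g)$ lattice points, of which $\ll\delta_0(g)/\delta_Q(a)$ lie in the Lie algebra of $M_Q$. Therefore (i) holds if $D\ll1$. Also $k(g)$ and $k_Q(g)$ are $\ll\|f\|\delta_0(g)$, so (ii) holds if $D\ll m$.

If $D$ is large, all lattice points of the box lie in the Lie algebra of $Q$. Write $\log\gamma=Z+Z'$, with $Z$ nilpotent in the Lie algebra of $M_Q$ and $Z'\in\uuu_Q(F)$. For fixed $Z$, the group $Q$ is inducing for $\gamma$ exactly when the rank of $\ad(Z+Z')$ takes its maximal value on $Z+\uuu_Q$. The other $Z'$ are thus zeros of a non-zero polynomial of degree at most $\dim G$, namely a minor. All sides of the box for $Z'$ have length $\gg D$, so the proportion of such zeros is $\ll1/D$. This proves (i).

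For (ii) we may assume $D\geq Cm$. By (i), we may replace $k(g)$ by
\[
\sum_Z\sum_{Z'\in\uuu_Q(F)}\Phi_Z(Z'),\qquad\Phi_Z(Z')=f(g^{-1}\exp(Z+Z')g),
\]
where $Z$ runs over those elements for which the class of $\exp Z$ in $M_Q$ induces to $\VVV$. The map $n\mapsto\log(\exp(Z)n)-Z$ is an $F$-isomorphism $U_Q\to\uuu_Q$, so it has constant Jacobian and preserves the adelic measure. Hence $k_Q(g)=\sum_Z\int_{\uuu_Q(\A)}\Phi_Z$.

Put $\Lambda_Q=\Lambda\cap\uuu_Q(F)$. The map $\exp$ is polynomial on nilpotent elements, and the finite part of $g$ lies in a compact set. So $\Phi_Z$ is invariant under translation by $m_0m\Lambda_Q\otimes\widehat\Z$ for a fixed integer $m_0$. The product of this group with a fundamental parallelepiped of $m_0m\Lambda_Q$ is a fundamental domain for $\uuu_Q(F)$ in $\uuu_Q(\A)$, of volume one. The map $\Ad(a)^{-1}$ contracts $\uuu_Q(F_\infty)$ by a factor $\ll1/D$, so $\Phi_Z$ varies by $\ll m\|f\|/D$ on each translate of this domain. Only $\ll\delta_Q(a)$ translates meet its support. Thus the sum and the integral of $\Phi_Z$ differ by $\ll m\|f\|\delta_Q(a)/D$. Summing over $Z$ gives (ii).
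\end{proof}

\section{Estimates for the unipotent contribution; proof of Theorems \ref{thm_formula} and \ref{thm_bound}}\label{sec_main}

\begin{proposition}\label{prop_global}
Let $\Xi\subseteq G(\A)$ be compact, let $f\in C_c^\infty(G(\A))$ be supported in $\Xi$ and of level $m$, and let $y$ be a deformation. For $t\geq C(1+|y|)$ we have
\[
I^t(f,y)=\sum_{Q\in\FFF_\std}J_\VVV^{M_Q}(f_{Q,y+t})+O_\Xi\big(m\|f\|e^{-ct}\big).
\]
\end{proposition}

We postpone the proof to \S\ref{sec_proof} and first derive the theorems.

\begin{proof}[Proof of Theorems \ref{thm_formula} and \ref{thm_bound}]
We argue by induction on the semisimple $F$-rank, and assume Theorem \ref{thm_bound} for all proper Levi subgroups. Write $N=N_S$ and $A(t)=A^S(u,t)$. Define
\begin{equation}\label{polynomial}
p(t)=\sum_{M\in\LLL}\frac{|W^M|}{|W^G|}\,V_M(e)\,t^{\dim\aaa_M^G}\sum_{u'\in\Ufrak_S^M}\nu(u',u)\,a^M(u',S).
\end{equation}
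This polynomial has degree at most $r$, and $p(0)=a^G(u,S)$.

\emph{Step 1: the asymptotics of $A(t)$.} Let $y$ and $f_\eps$ be as in Lemma \ref{lem_test}. We have $\nu(u',u)=J_M^M(u',f_1^{(P_1)})$, and $f_1$ is at most $N^B$ times the product of a fixed function on $G(F_{S_0})$ with $\One_{\cpt_{S\setminus S_0}}$. The induction hypothesis therefore gives
\begin{equation}\label{levi_bound}
\sum_{M\neq G}\ \sum_{u'\in\Ufrak_S^M}\nu(u',u)\,|a^M(u',S)|\leq N^B .
\end{equation}

Conjugation by a representative in $\cpt$ of $s\in W^G$ carries $f_{Q,y}$ to $f_{sQ,y}$. By the Weyl invariance of Arthur's distributions \cite[\S\S2--3]{Ar81}, the number $J_\VVV^{M_Q}(f_{Q,y})$ depends only on the $W^G$-orbit of $Q$. This orbit has $|W^G|/|W^{M_Q}|$ elements. Applying \eqref{fine} to each $M_Q$, we see that the main term of Proposition \ref{prop_global} equals
\[
\sum_{M\in\LLL}\frac{|W^M|}{|W^G|}\sum_{u'\in\Ufrak_S^M}a^M(u',S)\sum_{Q\in\FFF(M)}J_M^{M_Q}(u',f_{Q,y+t}).
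\]
Lemmas \ref{lem_test} and \ref{lem_local}, together with \eqref{levi_bound}, now give
\[
I^t(f_\eps,y)=p(t)+O\big(N^B(\eps t^r+\eps^{-B}e^{-ct})\big)\qquad(t\geq B\log N).
\]
By Lemma \ref{lem_unfold}, $I^{t-\eps}(f_\eps,y)\leq A(t)\leq I^{t+\eps}(f_\eps,y)$. By \eqref{levi_bound}, $p(t\pm\eps)-p(t)\ll N^B\eps t^r$. Taking $\eps=e^{-ct/(B+1)}$, we find constants $\kappa_0,\vartheta>0$ such that
\begin{equation}\label{counting}
|A(t)-p(t)|\leq N^{\kappa_0}e^{-\vartheta t}\qquad(t\geq\kappa_0\log N).
\end{equation}

\emph{Step 2: the formula.} For $h\geq0$ and $\Re s>0$ we have $e^{-sh}=s\int_h^\infty e^{-st}dt$. Since $A(t)$ grows polynomially, \eqref{zeta} converges absolutely for $\Re s>0$, and
\begin{equation}\label{laplace}
\xi^S(u,s)=s\int_0^\infty A(t)e^{-st}\,dt=\sum_{j=0}^rp^{(j)}(0)\,s^{-j}+s\int_0^\infty(A(t)-p(t))e^{-st}\,dt .
\end{equation}
The last integral is holomorphic for $\Re s>-\vartheta$. This proves Theorem \ref{thm_formula}.

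\emph{Step 3: the bounds.} Take $t_0=B\log N$ so large that \eqref{counting} gives $|A(t)-p(t)|\leq1$ for $t\geq t_0$. Since $\deg p\leq r$,
\[
p(0)=\sum_{j=1}^{r+1}(-1)^{j-1}\binom{r+1}{j}p(jt_0).
\]
As $A$ is non-negative and non-decreasing, it follows that
\begin{equation}\label{majorant}
|a^G(u,S)|\leq2^{r+1}\big(1+A^S(u,t_1)\big),\qquad t_1=(r+1)t_0 .
\end{equation}

Put $f=f_{S_0}\otimes\One_{\cpt^{S_0}}$. This adelic function does not depend on $S$. Choose a compact subset of $\VVV(F_{S_0})$ which carries at least half of the integral of $f_{S_0}$ over each of the finitely many $G(F_{S_0})$-classes. On this set $\sum_{v\in S_0}b_v^0$ is bounded. By Lemma \ref{lem_measure} and Markov's inequality, $\sum_{v\in S\setminus S_0}b_v^0\ll\log N$ on at least half of the intersection of any class with $\cpt_{S\setminus S_0}$.

So there is $b\ll\log N$ with the following property. If $f_u$ is the restriction of $f$ to the part of the class of $u$ where $b^0\leq b$, then $J_G^G(u,f_u)\geq\frac14J_G^G(u,f)$. Since $\sum_uf_u\leq f$, Lemma \ref{lem_unfold} gives
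\[
\sum_uJ_G^G(u,f)\,A^S(u,t_1)\leq4\sum_uI^{t_1+b}(f_u,0)\leq4\,I^{t_1+b}(f,0).
\]
The function $f_{Q,0+t}$ is homogeneous of degree $\dim\aaa_Q^G$ in $t$, and $J_\VVV^{M_Q}$ vanishes if $\dim\aaa_Q^G>r$. By Proposition \ref{prop_global}, the right hand side is therefore $\ll(\log N)^r$. Moreover $\sum_uJ_G^G(u,f)\ll1$, because $\mu_v(\cpt_v)\leq1$ outside $S_0$. With \eqref{majorant} this proves \eqref{mass}.

Finally, choose $f_{S_0}$ with a positive integral over every class in $\VVV(F_{S_0})$. Then $J_G^G(u,f)\gg N^{-B}$ by Lemma \ref{lem_measure}, and the bound for a single coefficient follows from \eqref{mass}.
\end{proof}

\section{Proof of Proposition \ref{prop_global}}\label{sec_proof}
We use induction on the semisimple $F$-rank. In rank zero there is no truncation and nothing to prove. Put $T=T_0+t\rho^\vee$ and
\[
j(t,y;f)=\int_{G(F)\backslash G(\A)^1}F^y(g,t)\,k(g)\,dg .
\]

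The integrands of $I^t(f,y)$ and $j(t,y;f)$ agree where $F^y(g,t)=1$. Let $g\in\Sie$ with $F^y(g,t)=0$, and take $\alpha$ from Lemma \ref{lem_trunc}(ii). At $g$, only those $\gamma$ contribute to $I^t(f,y)$ for which $P_\alpha$ is not inducing. By Lemma \ref{lem_count}(i) their number is $\ll\delta_0(g)e^{-c(t+\|H_0(g)\|)}$. Hence \eqref{siegel} gives
\begin{equation}\label{compare}
I^t(f,y)=j(t,y;f)+O(\|f\|e^{-ct}).
\end{equation}

Next, by Lemma \ref{lem_trunc}(iv),
\[
j(t,y;f)=\sum_{Q\in\FFF_\std}\int_{Q(F)\backslash G(\A)^1}F^Q(g,T)\,\Gamma_Q\big(H_0(g)-T,Y_Q(g)\big)\,k(g)\,dg .
\]
By Lemma \ref{lem_trunc}(iii), Lemma \ref{lem_count}(ii) and \eqref{siegel}, we may replace $k$ by $k_Q$ in the term of $Q$, with an error $O(m\|f\|e^{-ct})$. Now write $g=nalk$ with $n\in U_Q(\A)$, $a\in A_Q^{G,\infty}$, $l\in M_Q(\A)^1$ and $k\in\cpt$. Then $Y_Q(g)=Y_Q(k)$ and $k_Q(g)=\delta_Q(a)k_Q(lk)$. Integration over $n$, $a$ and $k$ yields
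\begin{equation}\label{recursion}
j(t,y;f)=\sum_{Q\in\FFF_\std}j^{M_Q}(t,0;f_{Q,y})+O(m\|f\|e^{-ct}).
\end{equation}
Here $j^{M_Q}$ is the analogue of $j$ for $M_Q$, summed over the classes which induce to $\VVV$. We have used Lemma \ref{lem_trunc}(i), and the fact that $T_0$ and $\rho^\vee$ project to the corresponding points for $M_Q$. The term of $Q=G$ equals $j(t,0;f)$.

Consider the polynomial
\[
\Pi_y(t)=\sum_{Q\in\FFF_\std}J_\VVV^{M_Q,T}(f_{Q,y}),
\]
and put $E(t,y)=j(t,y;f)-\Pi_y(t)$. By \eqref{arthur_asymp} and \eqref{recursion}, $E(t,y)\to0$ as $t\to\infty$. The definition of $F^y$ gives $j(t+t',y;f)=j(t,y+t';f)$. Hence $\Pi_y(t+t')=\Pi_{y+t'}(t)$, and in particular
\[
\Pi_y(t)=\Pi_{y+t}(0)=\sum_{Q\in\FFF_\std}J_\VVV^{M_Q}(f_{Q,y+t}).
\]

It remains to bound $E(t,y)$. The functions $f_{Q,y}$ have level $m$, are supported in a compact set depending only on $\Xi$, and satisfy $\|f_{Q,y}\|\ll(1+|y|)^{\dim\aaa_Q^G}\|f\|$. We apply the induction hypothesis and \eqref{compare} to the terms with $Q\neq G$ in \eqref{recursion}. Since $|y|\ll t$, we obtain, with a smaller $c$,
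\[
E(t,y)=E(t,0)+O(m\|f\|e^{-ct}).
\]
For the deformation $0+1$ this says that $E(t+1,0)-E(t,0)\ll m\|f\|e^{-ct}$. Sum this over $t,t+1,t+2,\dots$, and use that $E(t,0)\to0$. We get $E(t,0)\ll m\|f\|e^{-ct}$, and hence the same bound for $E(t,y)$. Together with \eqref{compare} this proves the proposition. \qed

\section{Examples: Coefficients for $\Sp_{2n}$, $\SL_2$ and $\GL_3$}\label{sec_examples}
\subsection{Coefficients for $\Sp_{2n}$}
Let $F=\Q$ and $G=\Sp_{2n}$ with $n\neq2$. Let $Q=LU$ be the Siegel parabolic subgroup, so that $L=\GL_n$ and $\uuu$ is the space of symmetric matrices. Let $\VVV$ be the class of Jordan type $(2^n)$. Its rational classes are represented by $\gamma=\exp X$, where $X$ runs over the non-degenerate quadratic forms of rank $n$ up to equivalence. By the rules for induction \cite[\S7.3]{CM93}, $\PPP_\gamma=\{Q\}$. Further $G_\gamma=\SO_X\ltimes U$, $\aaa_\gamma^G=0$ and $\chi_Q=\det^{n+1}$. For $l\in L(\A^S)$ we have $h_{\gamma,Q}(l)=-\frac{n+1}2\log|\det(\Ad(l)^{-1}X)|$.

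All the groups $\SO_X$ have the same Tamagawa number, and $\SO_X(\Q_v)\backslash L(\Q_v)$ is a double cover of the orbit of $X$. The Iwasawa decomposition therefore shows that $\xi^S(u,s)$ is a positive constant multiple of $Z^S(u,\frac{n+1}{2e_Q}s)$, where
\[
Z^S(u,s)=\sum_{X}\ \prod_{p\notin S}\frac{2}{\prod_{i=1}^n(1-p^{-i})}\int_{\uuu(\Z_p)\cap\Ad(L(\Q_p))X}|\det X'|_p^s\,dX' .
\]
The sum runs over the rational forms in the $S$-adic class of $u$. This is the adelic form of Shintani's zeta function of symmetric matrices \cite{Sh75}, with local conditions at $S$ and the variable shifted by $(n+1)/2$.

Give $\aaa_L$ the measure defined by $\log|\det|$. Then $V_L(e)=2e_Q/(n+1)$ and $\nu(1,u)=1$, and $L$ has $|W^G|/(2|W^L|)$ conjugates in $\LLL$. The residue given by \eqref{polynomial} now determines the constant. Writing $Z^S(u,s)=\lambda_{-1}s^{-1}+\lambda_0+\dots$, we obtain
\begin{equation}\label{siegel_class}
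a^G(u,S)=\tfrac12\vol\big(\GL_n(\Q)\backslash\GL_n(\A)^1\big)\,\frac{\lambda_0}{\lambda_{-1}} .
\end{equation}
For the case $n=2$, which has further inducing parabolic subgroups, see \cite{HW18}.

\subsection{Coefficients for $\SL_2$}
Take $n=1$, $2\in S$ and $\vol(\Q^\times\backslash\A^1)=1$. Put $q=4N_S$ and $\zeta_S(1)=\prod_{p\in S}(1-p^{-1})^{-1}$. An element $u\in\Q_S^\times/(\Q_S^\times)^2$ is uniquely the product of a signed divisor of $N_S$ with a square class of $\prod_{p\in S}\Z_p^\times$. The latter corresponds to one of the $2^{|S|}$ square classes $\CCC_u\subseteq(\Z/q\Z)^\times$, and $Z^S(u,s)=\sum_{k\geq1,\,k\in\CCC_u}k^{-1-s}$.

For $1\leq k\leq q$, the series $\sum_{j\geq0}(k+jq)^{-1-s}$ has residue $1/q$ at $s=0$, and constant term $1/k-(\log q+O(1))/q$. Hence \eqref{siegel_class} becomes
\[
a^G(u,S)=2^{|S|-1}\zeta_S(1)\sum_{k\in\CCC_u,\ 1\leq k\leq q}\frac1k-\frac12\log q+O(1).
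\]
Let $S$ consist of $\infty$ and the first $|S|-1$ primes, so that $\log N_S\sim|S|\log|S|$. For the trivial square class we get $a^G(u,S)\gg2^{|S|}$, which exceeds every power of $\log N_S$.

Now let $f=f_\infty\otimes\One_{\cpt_\fin}$ with $f_\infty\geq0$ and $\mu_\infty(f_\infty)=1$. The numbers $J_G^G(u,f)$ for which $\CCC_u$ is a given class add up to $2^{-|S|}$. Keep only those classes which contain a positive integer $k\leq x=2^{|S|/2}$. Then the left hand side of \eqref{mass} is at least
\[
\frac{\zeta_S(1)}2\sum_{k\leq x,\ (k,q)=1}\frac1k-O(x2^{-|S|}\log q)\geq\frac12\log x-o(1)\gg\frac{\log N_S}{\log\log N_S}.
\]

\subsection{Coefficients for $\GL_3$}
This example shows the role of $\aaa_\gamma^G$. Let $F$ be arbitrary and $\gamma=1+E_{13}$. The set $\PPP_\gamma$ consists of the two standard maximal parabolic subgroups, both with $e_P=3$, and $\aaa_\gamma^G$ is a line on which their characters are opposite. At $\mathrm{diag}(t_1,t_2,t_3)$ the two heights add up to $-3\log|t_3/t_1|$. Thus $A^S(\gamma,t)$ is a constant multiple of
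\[
\sum_{\mathfrak n}\mathrm N(\mathfrak n)^{-2}\max\{0,2t-\log\mathrm N(\mathfrak n)\}=2t\,\zeta_F^S(2)+(\zeta_F^S)'(2)+o(1),
\]
where $\mathfrak n$ runs over the ideals prime to $S$. Let $M=\GL_2\times\GL_1$. Normalise the orbital integral by $\nu(1,\gamma)=1$, and the measure on $\aaa_M^G$ by the fundamental weight. Then the coefficient of $t$ in \eqref{polynomial} is $2\vol(M(F)\backslash M(\A)^1)$. Hence
\[
a^G(\gamma,S)=\vol(M(F)\backslash M(\A)^1)\,\frac{(\zeta_F^S)'(2)}{\zeta_F^S(2)},
\]
in agreement with the value recorded in \cite{Ma15}.

\section{Coefficients for arbitrary elements; proof of Corollary \ref{cor_general}}\label{sec_general}
By the definition \cite[(8.1)]{Ar86}, the coefficient $a^M(\gamma,S)$ vanishes unless $\sigma$ is elliptic in $M$, and in that case
\[
a^M(\gamma,S)=[M_\sigma^+(F):M_\sigma(F)]^{-1}\sum_ua^{M_\sigma}(u,S),
\]
with $u$ as in the corollary. The group $M_\sigma$ is connected and reductive, so Theorem \ref{thm_formula} applies to each term as soon as $S$ contains the set $S_0$ belonging to $M_\sigma$. \qed

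\begin{thebibliography}{CGH16}
\bibitem[Ar78]{Ar78} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).
\bibitem[Ar81]{Ar81} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. 114 (1981).
\bibitem[Ar85]{Ar85} J. Arthur, \emph{A measure on the unipotent variety}, Canad. J. Math. 37 (1985).
\bibitem[Ar86]{Ar86} J. Arthur, \emph{On a family of distributions obtained from orbits}, Canad. J. Math. 38 (1986).
\bibitem[Ar88]{Ar88} J. Arthur, \emph{The local behaviour of weighted orbital integrals}, Duke Math. J. 56 (1988).
\bibitem[Ar05]{Ar05} J. Arthur, \emph{An introduction to the trace formula}, Clay Math. Proc. 4 (2005).
\bibitem[Be26]{Be26} T. Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.
\bibitem[Ch17]{Ch17} P.-H. Chaudouard, \emph{Sur la contribution unipotente dans la formule des traces d'Arthur pour les groupes g\'en\'eraux lin\'eaires}, Israel J. Math. 218 (2017).
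\bibitem[Ch18]{Ch18} P.-H. Chaudouard, \emph{Sur certaines contributions unipotentes dans la formule des traces d'Arthur}, Amer. J. Math. 140 (2018).
\bibitem[CGH16]{CGH16} R. Cluckers, J. Gordon, I. Halupczok, Appendix B to S. W. Shin, N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. 203 (2016).
\bibitem[CM93]{CM93} D. Collingwood, W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.
\bibitem[FHW18]{FHW18} T. Finis, W. Hoffmann, S. Wakatsuki, \emph{The subregular unipotent contribution to the geometric side of the Arthur trace formula for the split exceptional group $G_2$}, in: Geometric aspects of the trace formula, Springer, 2018.
\bibitem[FL16]{FL16} T. Finis, E. Lapid, \emph{On the continuity of the geometric side of the trace formula}, Acta Math. Vietnam. 41 (2016).
\bibitem[FL24]{FL24} T. Finis, E. Lapid, \emph{On the convergence of zeta functions of prehomogeneous vector spaces}, arXiv:2405.04153.
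\bibitem[Fl82]{Fl82} Y. Flicker, \emph{The trace formula and base change for $\GL(3)$}, Lecture Notes in Math. 927, Springer, 1982.
\bibitem[Ho87]{Ho87} W. Hoffmann, \emph{The nonsemisimple term in the trace formula for rank one lattices}, J. reine angew. Math. 379 (1987).
\bibitem[Ho16]{Ho16} W. Hoffmann, \emph{The trace formula and prehomogeneous vector spaces}, in: Families of automorphic forms and the trace formula, Springer, 2016.
\bibitem[HW18]{HW18} W. Hoffmann, S. Wakatsuki, \emph{On the geometric side of the Arthur trace formula for the symplectic group of rank 2}, Mem. Amer. Math. Soc. 255 (2018).
\bibitem[LS79]{LS79} G. Lusztig, N. Spaltenstein, \emph{Induced unipotent classes}, J. London Math. Soc. 19 (1979).
\bibitem[Ma15]{Ma15} J. Matz, \emph{Bounds for global coefficients in the fine geometric expansion of Arthur's trace formula for $\GL(n)$}, Israel J. Math. 205 (2015).
\bibitem[MM23]{MM23} J. Matz, W. M\"uller, \emph{Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion}, J. Funct. Anal. 284 (2023).
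\bibitem[Pa89]{Pa89} J. Pas, \emph{Uniform $p$-adic cell decomposition and local zeta functions}, J. reine angew. Math. 399 (1989).
\bibitem[Ra72]{Ra72} R. Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. 96 (1972).
\bibitem[Sh75]{Sh75} T. Shintani, \emph{On zeta-functions associated with the vector space of quadratic forms}, J. Fac. Sci. Univ. Tokyo 22 (1975).
\end{thebibliography}
\end{document}
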